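# Bridgeland Stability on Projective Space – First Walls for Pure Resolutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schmidt found the first Bridgeland wall on $\mathbb P^3$ for primitive classes $i\operatorname{ch}\mathcal O(m)-j\operatorname{ch}\mathcal O(n)$. We find it on $\mathbb P^d$, for every $d\ge3$ and every class, primitive or not, of a pure complex with at most $d-1$ terms. The wall separates the empty set from a projective moduli space of complexes. In positive rank, further wall crossings lead to the Gieseker moduli space. The bound on the number of terms is optimal.

## 1. Introduction

Wall crossing describes a moduli space of sheaves by starting from the empty set and passing through simpler spaces. Schmidt [Sch20, Theorem 1.1] carried out the first step on $\mathbb P^3$ for $v=i\operatorname{ch}\mathcal O(m)-j\operatorname{ch}\mathcal O(n)$, assuming that $(v_0,v_1,v_2)$ is primitive. We remove this assumption, allow any dimension, and allow longer resolutions.

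Fix integers $m_0>\dots>m_c$. A *pure complex* on $\mathbb P^d$ is a complex
$$B_c\otimes\mathcal O(m_c)\to\dots\to B_0\otimes\mathcal O(m_0)$$
in degrees $-c,\dots,0$, where the $B_k$ are vector spaces. No exactness is required. Its *type* is $\beta=(\dim B_k)_k$.

A *weight* for $\beta$ is a vector $\theta\in\mathbb Z^{c+1}$ with $\theta\cdot\beta=0$. The complex is *$\theta$-(semi)stable* if $\theta\cdot\beta'<(\le)\,0$ for the type $\beta'$ of every proper nonzero pure subcomplex. Pure complexes are the representations of an acyclic quiver with relations, so the $\theta$-semistable ones have a projective moduli space $K_\theta$ [Kin94].

**Theorem 1.1.** *Let $1\le c\le d-2$, let $\beta_0,\dots,\beta_c$ be positive integers, and put*
$$v=\sum_{k=0}^c(-1)^k\beta_k\operatorname{ch}\mathcal O_{\mathbb P^d}(m_k).$$
*Let $\theta$ be a weight with $\theta_0\beta_0+\dots+\theta_k\beta_k<0$ for some $k$. Then some path $\gamma:[0,1]\to\operatorname{Stab}(\mathbb P^d)$ has the following properties.*

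1. *Before the first wall, no object of class $v$ is semistable.*
2. *On the first wall, the semistable objects of class $v$ are exactly the pure complexes of type $\beta$.*
3. *After the first wall, the moduli stack is the stack of $\theta$-semistable pure complexes of type $\beta$, and the moduli space is $K_\theta$.*
4. *If $v$ has positive rank, the (semi)stable objects of class $v$ at $\gamma(1)$ are exactly the Gieseker (semi)stable sheaves.*

Truncations are subcomplexes, so every nonzero weight with $K_\theta\neq\emptyset$ satisfies the hypothesis. For $c=1$ we obtain the following extension of Schmidt's theorem.

**Corollary 1.2.** *Let $d\ge3$, $n<m$ and $i,j>0$. For $v=i\operatorname{ch}\mathcal O_{\mathbb P^d}(m)-j\operatorname{ch}\mathcal O_{\mathbb P^d}(n)$, the moduli stack after the first wall is smooth. If it is nonempty, its moduli space is irreducible, normal and projective. This space is smooth whenever $\gcd(i,j)=1$.*

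The range $c\le d-2$ covers the ideal sheaves of all arithmetically Cohen–Macaulay subschemes of positive dimension with a pure resolution. We show in Proposition 6.2 that, for a suitable weight, the first moduli space contains the ideal sheaves in these cases:

- rational normal curves;
- elliptic normal curves;
- positive dimensional complete intersections of any number of hypersurfaces of the same degree.

The two most natural strengthenings are false (Section 6.3). If $c=d-1$ and $m_0-m_c>d$, then no stability condition satisfies (2). For $c=2$, the first moduli space can be reducible.

Later work on $\mathbb P^3$ computed wall crossings for particular Hilbert schemes [Xia18, GLS18, Rez24] and produced a Gieseker chamber in positive rank [JLMM25]. In higher dimension, geometric stability conditions and their moduli spaces were constructed in [Li26, L+26]. Xu [Xu26] characterized Gieseker semistability by semistability along the entire tail of a ray. When the $m_k$ are consecutive, (1)–(3) can be read off from the Beilinson quiver. The point of Theorem 1.1 is that the degrees are arbitrary.

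### 1.1. Ingredients

Schmidt's proof analyzes equality in the Bayer–Macrì–Toda inequality [BMT14, Mac14]. We follow this strategy with the linear inequalities of Li [Li25], which come from his conjectural family of stability conditions indexed by interlacing polynomials. The key step is Theorem 4.3, which describes their equality cases.

That family on $\mathbb P^d$ and a Gieseker chamber inside it serve as tools, and we include proofs of both. The construction starts from [Liu21, Li26]. Its use of positive operators and transpositions is modelled on arguments of Lieb–Sokal [LS81] and Borcea–Brändén [BB09] for stable polynomials.

### 1.2. Further Questions

We do not prove (4) in rank zero, which [Sch20] includes for primitive two-term classes on $\mathbb P^3$. Statements (1)–(3) hold in every rank.

**Question 1.3.** What is the first wall for resolutions that are not pure, such as those of complete intersections of unequal degrees?

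### 1.3. Organization of the Article

Section 2 collects facts on deformations. Section 3 constructs the stability conditions, and Section 4 treats the inequalities. Section 5 concerns Gieseker stability. The main theorem and the examples are in Section 6.

### 1.4. Notation

We work over $\mathbb C$. In the statements above, objects are taken in the heart $\mathcal P((0,1])$.

| Symbol | Meaning |
|---|---|
| $H$ | hyperplane class on $\mathbb P^d$ |
| $\mathrm i$ | imaginary unit |
| $\phi^\pm(F)$ | extreme Harder–Narasimhan (HN) phases of $F$ |
| $m_\sigma(F)$ | mass: sum of the absolute values of the charges of the HN factors |

## 2. Stability Conditions and the Support Property

All stability conditions $\sigma=(Z,\mathcal P)$ satisfy the support property for some quotient lattice $\Gamma$ of the numerical Grothendieck group. We call $\sigma$ *full* if $\Gamma$ is the whole group. We use the following standard facts ([Bri07], [Bri08, §9], [BM11, §3]).

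- **(W1)** Masses and the phases $\phi^\pm$ are continuous. Stability is open and semistability is closed. The masses for two stability conditions in one component have bounded ratio.
- **(W2)** Along a compact path on which $Z$ is affine linear, the HN filtration of a fixed object changes at only finitely many points.
- **(W3)** Fix $v$ with $Z(v)\ne0$, and let $\sigma'$ be close to $\sigma$. An object of class $v$ is $\sigma'$-(semi)stable if and only if it lies in some $\mathcal P(\phi)$ and is $Z'$-(semi)stable with respect to its subobjects in $\mathcal P(\phi)$.

**Lemma 2.1.** *Let $W\in\operatorname{Hom}(\Gamma,\mathbb C)$. Suppose that the ratios $W(F)/Z(F)$, for $\sigma$-semistable $F$, lie in a closed convex set disjoint from $(-\infty,-1]$. Then $Z+sW$, $0\le s\le1$, lifts to a path of stability conditions starting at $\sigma$.*

*Proof.* The ratios are bounded by the support property. They therefore lie in a compact subset of a disc $|z-z_0|<r$ whose closure misses $(-\infty,-1]$. For small $\varepsilon>0$ the form
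$$r^2|Z|^2-|W-z_0Z|^2-\varepsilon\|\cdot\|^2$$
is nonnegative on semistable objects and negative definite on every $\ker(Z+sW)$. By [Bay19, Theorem 1.2], a path of charges with this property lifts. ∎

## 3. Construction and Basic Properties

A class $w$ on $\mathbb P^d$ defines a linear form on polynomials of degree at most $d$ by
$$\langle w,t^l\rangle=w_l:=l!\,H^{d-l}\operatorname{ch}_l(w).$$
Thus $\langle\mathcal O(m),f\rangle=f(m)$, and all $w_l$ are integers.

Let $U$ be the connected space of pairs $(b,q)$ of real polynomials such that

- $b$ has degree $d$, positive leading coefficient, and real roots $t_0>\dots>t_{d-1}$;
- $\deg q\le d$ and $(-1)^kq(t_k)>0$ for all $k$.

The residues of $q/b$ are positive. Hence the roots of $b-\mathrm iq$, where $q/b=-\mathrm i$, lie in the upper half plane. Let $\phi(t)$ be the continuous branch of $\frac1\pi\arg(-b(t)+\mathrm iq(t))$ with $\phi(t_0)=\frac12$. It is strictly increasing, and
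$$\phi(t_k)=\tfrac12-k,\qquad \phi(+\infty)=\phi(-\infty)+d\in(\tfrac12,\tfrac32).$$

**Theorem 3.1.** *There is a continuous family of full stability conditions $\sigma_{b,q}$ on $\mathbb P^d$, for $(b,q)\in U$, with*
$$Z(F)=-\langle F,b\rangle+\mathrm i\langle F,q\rangle .$$
*Every $\mathcal O(m)$ is stable of phase $\phi(m)$.*

### 3.1. Powers of an Elliptic Curve

Let $C$ be an elliptic curve without complex multiplication and $A=C^d$. Let $\mathcal R\subset H^*(A,\mathbb C)$ be the ring spanned by Hodge classes. It is generated by divisors [Ima76]. The numerical central charges are
$$Z_\omega(F)=-\int_A\omega\operatorname{ch}(F),\qquad\omega\in\mathcal R.$$

Identify $\operatorname{NS}(A)_{\mathbb R}$ with the symmetric $d\times d$ matrices. The product polarization $\Theta=H_1+\dots+H_d$ is the identity matrix. For a unit vector $u$ put $D_u=uu^T$. Call $u$ *rational* if it spans a rational line. In that case a positive multiple of $D_u$ is the class of the kernel of a surjection $A\to C$.

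An orthonormal basis containing $u$ identifies $H^*(A)$ with $H^*(C)^{\otimes d}$. Define $L_u$ and $\Lambda_u$ on the factor belonging to $u$ by
$$L_u:1\mapsto D_u,\qquad \Lambda_u:D_u\mapsto1,$$
and by zero in the other degrees. So $L_u$ is multiplication by $D_u$, and both operators are self-adjoint for the Poincaré pairing. On each factor, the Fourier–Mukai transform sends $1\mapsto-D_u$ and $D_u\mapsto1$, and preserves $H^1$. It therefore conjugates $L_u$ to $-\Lambda_u$.

Call an operator $X$ on $\mathcal R$ *positive* if
$$\Im\big(Z_{X\omega}(F)/Z_\omega(F)\big)\ge0$$
whenever $F$ is semistable for a stability condition with charge $Z_\omega$. Positivity is preserved by sums and by conjugation with the action of an autoequivalence on charges.

**Lemma 3.2.** *For rational $u$, the operators $L_u$ and $-\Lambda_u$ are positive.*

*Proof.* It suffices to treat $L_u$, and we argue as in [Li26, Lemma 2.3]. Let $D$ be the kernel of the corresponding map $f:A\to C$. Let $F$ be semistable of phase $\psi$, and consider the triangle
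$$F\to F\otimes\mathcal O_D\to F(-D)[1].$$
The group $\operatorname{Pic}^0(C)$ fixes $F\otimes\mathcal O_D$. It also fixes the stability condition [Pol07, Theorem 3.5.1], and hence each HN factor $G$ of $F\otimes\mathcal O_D$.

For a cohomology sheaf $\mathcal H$ of $G$ and a line bundle $M$, the sheaf $f_*(\mathcal H\otimes M)$ is then $\operatorname{Pic}^0(C)$-invariant, so it is torsion. Taking $M$ sufficiently ample shows that $G$ is supported on finitely many fibres. Thus $G(D)\cong G$.

By the triangle, the first HN factor maps nontrivially to $F$ or $F[1]$. Likewise, the last one receives a nonzero map from $F$ or $F[1]$. Hence $F\otimes\mathcal O_D\in\mathcal P([\psi,\psi+1])$. Its Chern character is $D\cdot\operatorname{ch}(F)$, which proves the claim. ∎

Let $\Omega\subset\mathcal R$ be the set of $\omega$ for which $Z_\omega$ is the charge of a full stability condition. It is invariant under $\mathbb C^*$.

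**Lemma 3.3.** *We have $e^{-\mathrm i\Theta}\in\Omega$.*

*Proof.* There is a stability condition $\sigma$ with this charge ([Liu21], [Li26, Theorem 5.2]). We show that it is full.

Fix an orthonormal basis of rational vectors $u_l$ and write $D_l=D_{u_l}$. For $I\subset\{1,\dots,d\}$ put
$$\omega_I=e^{-\mathrm i\Theta}\prod_{l\in I}(1-\mathrm iD_l).$$
We construct inductively a stability condition $\sigma_I$ with charge $Z_{\omega_I}$ and mass comparable to $m_\sigma$.

Let $l\notin I$, let $F$ be $\sigma_I$-semistable, and put $y=Z_{D_l\omega_I}(F)/Z_{\omega_I}(F)$. Then $\Im y\ge0$. The $l$-th tensor factor of $\omega_I$ is $1-\mathrm iD_l$, so
$$-e^{nD_l}\Lambda_{u_l}e^{-nD_l}\omega_I=(n+\mathrm i)\omega_I+(n+\mathrm i)^2D_l\omega_I.$$
Whenever $nD_l$ is integral, positivity gives
$$1+(n^2-1)\Im y+2n\Re y\ge0.$$
Taking $n=0$ and two values of opposite sign bounds $y$ independently of $F$.

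Thus $\sigma_I$ has the support property for the image of $(Z_{\omega_I},Z_{D_l\omega_I})$, which is a lattice in $\mathbb Q(\mathrm i)^2$. Lemma 2.1 with $W=-\mathrm iZ_{D_l\omega_I}$ produces $\sigma_{I\cup\{l\}}$, and (W1) compares the masses.

It follows that $|Z_{\omega_I}(F)|\le m_{\sigma_I}(F)$ is bounded by a multiple of $m_\sigma(F)$. Up to a scalar, a nonzero product of classes $D_u$ depends only on the span of the vectors $u$. By Gram–Schmidt, the $\omega_I$ for all choices of basis span $\mathcal R$. So $\sigma$ is full. ∎

**Proposition 3.4.** *If $\Im z_k>0$ for all $k$, then $\Omega$ contains*
$$\omega(z)=\frac1{d!}\sum_{\tau\in S_d}\prod_{k=1}^d(1-z_{\tau(k)}H_k).$$

*Proof.* We first show that $\omega(z)$ lies in the closure $\overline\Omega$. If $X$ is positive and $\Im\zeta>0$, Lemma 2.1 with $W=\zeta^{-1}Z_{X\omega}$ shows that $X+\zeta$ preserves $\Omega$. Hence $X+\zeta$ preserves $\overline\Omega$ whenever $\Im\zeta\ge0$.

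Let $e_k$ be the standard basis. Applying all $L_{e_k}$ to $e^{-\mathrm i\Theta}$ gives $H_1\cdots H_d$. Applying all $z_k-\Lambda_{e_k}$ then shows that $\prod(1-z_kH_k)\in\overline\Omega$.

The operator $-(L_u-\Lambda_u)^2$ also preserves $\overline\Omega$. On the factor belonging to $u$, it is the identity in even degree and zero in odd degree. So it equals $\frac12(1+s_u)$, where $s_u$ is induced by the reflection in $u$. For $u=(e_k-e_l)/\sqrt2$, this reflection is a transposition. The powers of the product of these orthogonal projections, taken over all transpositions, converge to the average over $S_d$. Thus $\omega(z)\in\overline\Omega$.

To pass to $\Omega$, choose $0<\varepsilon<\min\Im z_k$. Then
$$\omega'=e^{\mathrm i\varepsilon\Theta}\omega(z)=\omega(z_1-\mathrm i\varepsilon,\dots,z_d-\mathrm i\varepsilon)$$
is a limit of classes $\omega_n\in\Omega$.

Let $r=\dim\mathcal R$. As $\xi$ runs over any nonempty open subset of $\operatorname{NS}(A)_{\mathbb R}$, the classes $e^{-\mathrm i\xi}$ span $\mathcal R$. We can therefore choose $\xi_j$ close to $\frac{j}{r+1}\varepsilon\Theta$ such that $e^{-\mathrm i\xi_1},\dots,e^{-\mathrm i\xi_r}$ is a basis. Put $\xi_0=0$ and $\xi_{r+1}=\varepsilon\Theta$. Each $\xi_{j+1}-\xi_j$ is positive definite, hence a positive combination of finitely many $D_u$ with $u$ rational.

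For $\omega\in\Omega$, the path $e^{-\mathrm isD_u}\omega=(1-\mathrm isD_u)\omega$, $s\ge0$, lifts by Lemma 2.1. Along it, positivity of $L_u$ says that $\frac{d}{ds}\log|Z(G)|\ge0$ for every semistable $G$. By (W1) and (W2), masses do not decrease.

Concatenating such paths, we obtain full stability conditions $\sigma_{n,j}$ belonging to $e^{-\mathrm i\xi_j}\omega_n$, with masses nondecreasing in $j$. If $F$ is $\sigma_{n,r+1}$-semistable, then
$$|Z_{e^{-\mathrm i\xi_j}\omega_n}(F)|\le m_{\sigma_{n,j}}(F)\le|Z_{e^{-\mathrm i\varepsilon\Theta}\omega_n}(F)|,\qquad1\le j\le r.$$
Since $\omega'$ is a unit, the classes $e^{-\mathrm i\xi_j}\omega_n$ converge to a basis of $\mathcal R$. So for large $n$, the $\sigma_{n,r+1}$ satisfy the support property with one constant. Their charges converge to $Z_{\omega(z)}$, and Lemma 2.1 gives $\omega(z)\in\Omega$. ∎

### 3.2. Descent

Let $\pi:A\to\mathbb P^d$ be the quotient by $\mathcal G=(\mathbb Z/2)^d\rtimes S_d$, so that $\pi^*H=2\Theta$. We need three known results.

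(a) For every numerical stability condition on $A$, skyscraper sheaves are stable of one phase [FLZ22, Theorem 1.1]. Applying autoequivalences shows that line bundles are stable too.

(b) Consider the lattice defined by pairing with the monomials in $H_1,\dots,H_d$. A stability condition for this lattice is determined by its charge and the phase of skyscraper sheaves. This is due to Li, Macrì, Perry, Stellari and Zhao; see [Li26, Theorem 5.1].

(c) A $\mathcal G$-invariant stability condition induces one on $\mathbb P^d$, with charge $Z\circ\pi^*$ and slices $\{F:\pi^*F\in\mathcal P(\psi)\}$ [Li26, §6]. Only invariance is needed. Indeed, $\pi^*\pi_*F$ is filtered by objects $g^*F(-D)$, with $g\in\mathcal G$ and $D$ a sum of fibres of the projections. For $F\in\mathcal P(\psi)$ these lie in $\mathcal P(\le\psi)$, so [Li26, Proposition 3.4] applies.

*Proof of Theorem 3.1.* Write $b-\mathrm iq=\lambda\prod(t-z_k)$ and put $\omega=2^{-d}\lambda\,\omega(2z)$. Then
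$$Z_\omega(\pi^*\mathcal O(m))=-b(m)+\mathrm iq(m).$$
Proposition 3.4 gives a stability condition with charge $Z_\omega$. After an even shift, skyscraper sheaves have phase $\phi(+\infty)$. By (b), this stability condition is unique and $\mathcal G$-invariant. It depends continuously on $(b,q)$ because the map to charges is a local homeomorphism. Let $\sigma_{b,q}$ be its descent under (c).

By (a), $\mathcal O(m)$ is stable. Its phase is $\phi(m)+2n$, with $n\in\mathbb Z$ constant on $U$. There are nonzero maps $\pi^*\mathcal O(m)\to\mathcal O_x\to\pi^*\mathcal O(m)[d]$, so this phase lies in $[\phi(-\infty),\phi(+\infty)]$. Choosing $t_0<m$ gives $n\le0$, and choosing $t_{d-1}>m$ gives $n\ge0$. ∎

## 4. Stability on $\mathbb P^d$

Write $\mathcal C_b=\mathcal P(\frac12)$ for the slice of $\sigma_{b,q}$. It does not depend on $q$. Indeed, the allowed $q$ form a convex set on which $\Re Z$ is constant. By (W1) and (W2), the signs of $\phi^\pm(F)-\frac12$ are constant on this set.

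**Lemma 4.1.**

1. *If $F\in\mathcal C_b$ and $m>t_k$, then $H^a(F(-m))=0$ for $a\le-k$.*
2. *If $\phi^-(F)\ge\frac12$ and $m-d-1<t_{d-1}$, then $H^a(F(-m))=0$ for $a>0$.*
3. *Every nonzero sheaf has $\phi^+<\frac32$.*

*Proof.* In (1), $\mathcal O(m)$ has phase greater than $\frac12-k$. In (2), $\mathcal O(m-d-1)[d]$ has phase less than $\frac32$, and we apply Serre duality. Letting $m\to-\infty$ in (2) shows that objects of phase at least $\frac32$ have cohomology sheaves only in negative degrees. They admit no nonzero map to a sheaf, which gives (3). ∎

An object $F\in\mathcal C_b$ satisfies $\langle F,b\rangle=0$. So there are unique real numbers $a_k(F)$, additive in $F$, with
$$\langle F,f\rangle=\sum_{k=0}^{d-1}(-1)^ka_k(F)f(t_k)\qquad(\deg f\le d).$$
The following are the inequalities of [Li25].

**Lemma 4.2.** *We have $a_k(F)\ge0$ for all $F\in\mathcal C_b$.*

*Proof.* For every allowed $q$ we have $\sum a_k(F)|q(t_k)|=\Im Z(F)\ge0$. The positive numbers $|q(t_k)|$ can be chosen freely. ∎

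**Theorem 4.3.** *Let $F\in\mathcal C_b$ be stable, and suppose that $a_l(F)=0$ for some $l$. Then exactly one coefficient $a_k(F)$ is nonzero. If the corresponding root $t_k$ is an integer, then $F\cong\mathcal O(t_k)[k]$.*

*Proof.* Suppose that two coefficients are nonzero. A polynomial $g$ of degree at most $d-2$ can take arbitrary values at the roots other than $t_l$. Since the numbers $t_k-t_l$ are distinct, we can choose a real $g$ with
$$\langle F,(t-t_l)g\rangle=0,\qquad\langle F,g\rangle=-1.$$
Put $b_s=b+s(t-t_l)g$. For small $s>0$, the object $F$ is still stable, and its charge is unchanged. So $F\in\mathcal C_{b_s}$. The $l$-th root of $b_s$ is still $t_l$, and the corresponding coefficient $a_l^s(F)$ satisfies
$$a_l^s(F)\,|b_s'(t_l)|=\Big\langle F,\frac{b_s}{t-t_l}\Big\rangle=-s.$$
This contradicts Lemma 4.2.

Now suppose that only $a_k(F)$ is nonzero and that $t_k=m\in\mathbb Z$. Keep $t_k$ fixed and move the other roots continuously into $(m-1,m+1)$, preserving their order. We may take $q=b'$ along this path.

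The set of parameters at which $F\in\mathcal C_b$ is closed. At such a parameter, Lemma 4.2 shows that every stable factor of $F$ has class proportional to $\operatorname{ch}\mathcal O(m)$. These factors remain stable of phase $\frac12$ nearby, so the set is also open. Thus $F\in\mathcal C_b$ at the end of the path.

There, Lemma 4.1 gives $H^*(F(-m-n))=0$ for $n=1,\dots,d$. By Beilinson's theorem, $F$ is a sum of shifts of $\mathcal O(m)$. As $F$ is stable of phase $\frac12$ at the starting point, it is $\mathcal O(m)[k]$. ∎

## 5. Connecting Bridgeland Stability and Gieseker Stability

For $R\ge2$ and $1\le k\le d-1$, put $T_k=R^{2^{k-1}}$ and $P_k=T_1\cdots T_k$. With $P_0=1$ we have $T_k=RP_{k-1}$. Define
$$\rho=\prod_{k=1}^{d-1}\Big(1+\frac t{T_k}\Big)=\sum_le_lt^l,\qquad x_w(R)=\frac{\langle w,t\rho\rangle}{\langle w,\rho\rangle}.$$
Note that $1\le e_lP_l\le2^d$ for $l\le d-1$.

For $N\ge1$, $|x|\le N-1$ and $R\ge2N$, we use the pair
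$$b=(t-x)\rho,\qquad q=(N^2-t^2)\sum_{k=1}^{d-1}\frac{\rho}{1+t/T_k}.$$
It lies in $U$, with $t_0=x$ and $t_k=-T_k$. Write $\mathcal C_{x,R}=\mathcal C_b$, which is independent of $N$.

**Theorem 5.1.** *Let $v$ have positive rank. For $R\gg0$, the objects of class $v$ in $\mathcal C_{x_v(R),R}$ are exactly the Gieseker semistable sheaves. The stable objects also agree.*

We use the norm
$$\|w\|_R=\max\{|w_0|,\ |w_1|,\ |w_2|/P_0,\ \dots,\ |w_d|/P_{d-2}\},$$
which is nonincreasing in $R$. Write $w>0$ if the first nonzero $w_l$ is positive. Equivalently, the Hilbert polynomial of $w$ is eventually positive.

**Lemma 5.2.** *Fix $N$ and $M$, and let $|x|\le N-1$. The following hold for $R\gg0$, with constants depending only on $d$, $N$ and $M$.*

1. *We have $|\langle w,q\rangle|=O(\|w\|_R)$ for all $w$, and $\|F\|_R=O(\langle F,q\rangle)$ for $F\in\mathcal C_{x,R}$.*
2. *If $\|w\|_R\le M$, then $\langle w,\rho\rangle=w_0+O(1/R)$ and $\langle w,t\rho\rangle=w_1+O(1/R)$.*
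3. *If $w>0$ is integral, $w_0=0$ and $\|w\|_R\le M$, then $\langle w,b\rangle>0$.*

*Proof.* The bounds on $e_l$ give (2) and the first half of (1).

For the second half, $q(x)$ is bounded below by a positive constant. Up to a constant, $|q(-T_k)|$ is at least
$$T_k^{k+1}/P_{k-1}=\max_{0\le l\le d-2}T_k^{l+2}/P_l.$$
Now compare $\langle F,q\rangle=\sum a_k|q(t_k)|$ with $|\langle F,t^l\rangle|\le\sum a_k|t_k|^l$.

For (3), write
$$\langle w,b\rangle=\sum_{l=0}^{d-1}(e_l-xe_{l+1})w_{l+1}.$$
If $w_{j+1}$ is the first nonzero entry, its term is at least $1/(2P_j)$. The term with index $l>j$ is $O(1/T_l)$, and $T_l\ge RP_j$. ∎

**Lemma 5.3.** *For every $M$ there is $R_0$ with the following property. Let $R\ge R_0$, $|x|\le M$, and $0\ne F\in\mathcal C_{x,R}$ with $\|F\|_R\le M$.*

1. *The rank of $F$ is positive, and its stable factors have classes proportional to $[F]$.*
2. *We have $F\in\mathcal C_{x_F(R'),R'}$ for every $R'\ge R_0$ with $\|F\|_{R'}\le M$.*
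3. *$F$ is a Gieseker semistable sheaf.*

*Proof.* Take $N=M+2$. We prove (1) for $|x|\le M+1$. By Lemma 5.2(3), the rank is nonzero. It is positive by Lemma 5.2(2), because $\langle F,\rho\rangle=a_0(F)\rho(x)\ge0$.

A stable factor $G$ satisfies $\langle G,q\rangle\le\langle F,q\rangle$, so $\|G\|_R$ is bounded in terms of $M$. The class
$$w(G)=\operatorname{rk}(F)[G]-\operatorname{rk}(G)[F]$$
has rank zero and bounded norm, and it vanishes on $b$. By Lemma 5.2(3), it is zero.

The values $R'$ in (2) form an interval containing $[R,\infty)$. On it $|x_F(R')|\le M+1$, and $x_F(R)=x$. The set where $F\in\mathcal C_{x_F(R'),R'}$ is closed, and it is open by (1). This proves (2).

For any $n$ we can choose $R'>n$, so Lemma 4.1(1) gives $H^a(F(n))=0$ for $a<0$. Lemma 4.1(2) gives the same for $a>0$ and $n\gg0$. Hence $F$ is a sheaf.

Let $G\subset F$ be a proper nonzero subsheaf. A finite resolution by sums of line bundles shows that $\phi^-(G)>-\frac12$ for $R'\gg0$. With Lemma 4.1(3), we get $F/G\in\mathcal P([\frac12,\frac32))$. Therefore $\langle G,b\rangle\le0$, and Lemma 5.2(3) excludes $w(G)>0$. Thus $F$ is torsion free and Gieseker semistable. ∎

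*Proof of Theorem 5.1.* By Lemma 5.3, the set of objects of class $v$ in $\mathcal C_{x_v(R),R}$ is independent of $R\gg0$ and consists of Gieseker semistable sheaves. It remains to show that a given Gieseker semistable sheaf $E$ belongs to this set for some large $R$.

Choose $N>|v_1/v_0|+2$ so large that

- $E$ has a finite resolution by sums of line bundles of degree greater than $-N$;
- $E$ embeds in some $\mathcal O(n)^{\oplus r}$ with $n<N-1$.

We have $\phi(-N)=0$ and $\phi(N)=1$. Applying Lemma 4.1(3) to the cokernel of the embedding, we get $E\in\mathcal P((0,1))$ for all $|x|\le N-1$. We also get $\phi^+(E)<\frac12$ for $x=N-1$.

Suppose that $E$ is not semistable at $x=x_v(R)$. Then $\phi^+(E)>\frac12$ there, so $\phi^+(E)=\frac12$ at some $x\in(x_v(R),N-1)$. Let $F\in\mathcal C_{x,R}$ be the first HN factor at this point.

Since $\langle F,q\rangle\le\langle E,q\rangle$, the norm $\|F\|_R$ is bounded independently of $R$. For $R\gg0$, Lemma 5.3 shows that $F$ is a Gieseker semistable sheaf of positive rank. Moreover,
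$$\langle E,b\rangle=(x_v(R)-x)\langle E,\rho\rangle<0=\langle F,b\rangle.$$
Lemma 5.2(3) gives $\operatorname{rk}(E)[F]-\operatorname{rk}(F)[E]>0$. So $F$ has larger reduced Hilbert polynomial than $E$, contradicting $\operatorname{Hom}(F,E)\neq0$.

In either sense, an object is strictly semistable exactly when it is an extension of two semistable objects with classes proportional to $v$. Applying the above to these finitely many classes identifies the stable objects. ∎

## 6. Examples in Bridgeland Stability

### 6.1. Pure Complexes

Put $S_k=\mathcal O(m_k)[k]$.

**Lemma 6.1.** *Let $c\le d-2$. The category of pure complexes is equivalent to the extension closure of $S_0,\dots,S_c$ in $D^b(\mathbb P^d)$. The stack of pure complexes of type $\beta$ is an open substack of the stack of complexes of [Lie06].*

*Proof.* Let $F,G$ be pure complexes, and let $\operatorname{Hom}^\bullet(F,G)$ be the complex of termwise homomorphisms. It vanishes in negative degrees, so there are no homotopies. Line bundles have cohomology only in degrees $0$ and $d$. Hence the cone of
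$$\operatorname{Hom}^\bullet(F,G)\to R\operatorname{Hom}(F,G)$$
lies in degrees at least $d-c\ge2$. This map is thus bijective on cohomology in degrees at most $1$, and injective in degree $2$.

Degree $0$ gives full faithfulness. By degree $1$, every morphism $F[-1]\to G$ is represented by a chain map, whose cone is a pure complex. Conversely, truncation writes every pure complex as an iterated extension of the $S_k$.

For $G=F$, the cohomology groups in degrees $0,1,2$ are the infinitesimal automorphisms, deformations and obstructions in the two stacks [Lie06, §3]. So the natural morphism of stacks is étale. It is injective on isomorphism classes and bijective on automorphism groups, hence an open immersion. ∎

*Proof of Theorem 1.1.* Choose $(b,q)\in U$ with $t_k=m_k$ for $0\le k\le c$. By Theorem 3.1, all $S_k$ are stable objects of $\mathcal C_b$. Hence every pure complex lies in $\mathcal C_b$.

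Conversely, let $E\in\mathcal C_b$ have class $v$. Then $a_k(E)=\beta_k$ for $k\le c$, and $a_k(E)=0$ for $k>c$. By Lemma 4.2, every stable factor also has $a_k=0$ for $k>c$. Since $c\le d-2$, this includes $k=d-1$. Theorem 4.3 now shows that every stable factor is one of the $S_k$. By Lemma 6.1, $E$ is a pure complex, and its type is $\beta$. The same argument shows that its subobjects in $\mathcal C_b$ are its pure subcomplexes. This proves (2).

Let $h$ be the polynomial of degree at most $c$ with $(-1)^kh(m_k)=\theta_k$. Consider $\sigma_{b+sh,q}$ for $|s|\le\varepsilon$. A pure complex of type $\beta'$ has
$$\Re Z=-s\,\theta\cdot\beta'.$$
For small $\varepsilon$, (W3) shows that the semistable objects of class $v$ are the $\theta$-semistable pure complexes if $s>0$, and the $(-\theta)$-semistable ones if $s<0$.

By hypothesis, some truncation has $\theta\cdot\beta'<0$. It destabilizes every pure complex for $-\theta$, which proves (1). For $s>0$, Lemma 6.1 identifies the stacks, and (3) follows.

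Start $\gamma$ with this segment. If $v$ has positive rank, continue inside the connected space $U$ to a point given by Theorem 5.1. This proves (4). ∎

*Proof of Corollary 1.2.* Take $\beta=(i,j)$ and $\theta=(-j,i)$. The stack is an open substack of the quotient of the vector space $\operatorname{Hom}(\mathcal O(n)^{\oplus j},\mathcal O(m)^{\oplus i})$ by $GL_j\times GL_i$. So it is smooth, and its GIT quotient is normal and irreducible if nonempty. If $\gcd(i,j)=1$, all semistable points are stable and have only scalar automorphisms. The quotient is then smooth. ∎

### 6.2. Ideal Sheaves

**Proposition 6.2.** *Let $Y\subset\mathbb P^d$ be arithmetically Cohen–Macaulay, of positive dimension and codimension $c+1\ge2$. Suppose that the minimal free resolution of its ideal is pure, and that the stabilizer of $Y$ in $GL_{d+1}$ acts irreducibly on $B_c$. Then $\mathcal I_Y$ is stable after the first wall for $\theta=(-\beta_c,0,\dots,0,\beta_0)$.*

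*Proof.* Let $F$ be the resolution and put $V_k=H^0(\mathcal O(m_{k-1}-m_k))$. The minimal resolution of the coordinate ring has a dual that is again a minimal resolution. Hence the maps
$$B_k\to B_{k-1}\otimes V_k,\qquad B_{k-1}^*\to B_k^*\otimes V_k\tag{$*$}$$
are injective. So a nonzero pure subcomplex has $B_0'\ne0$, and one with $B'_c=B_c$ is all of $F$.

Let $F'$ be the sum of the stable subcomplexes of maximal slope $\theta\cdot\beta'/\sum\beta'_k$. It is invariant under the stabilizer and has $\theta\cdot\beta'\ge0$. Since $B_0'\neq0$, we get $B_c'\neq0$. Irreducibility gives $B_c'=B_c$, so $F'=F$. Thus $F$ is polystable. It is stable because $\operatorname{End}(\mathcal I_Y)=\mathbb C$. ∎

The irreducibility hypothesis is automatic for arithmetically Gorenstein $Y$, where $\beta_c=1$. This covers elliptic normal curves and complete intersections of equal degrees. For a rational normal curve, $B_c^*=H^0(\omega_Y(1))$ is an irreducible representation of $SL_2$. In each case, the first moduli space and the Gieseker moduli space share an open neighbourhood of $\mathcal I_Y$.

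### 6.3. Sharpness

**Proposition 6.3.** *If $c=d-1$ and $m_0-m_c>d$, then no stability condition on $\mathbb P^d$ satisfies statement (2) of Theorem 1.1.*

*Proof.* If (2) holds, then $\bigoplus S_k^{\oplus\beta_k}$ is semistable, so all $S_k$ are semistable of one phase. We have
$$\operatorname{Ext}^1(S_0,S_c)=H^d(\mathcal O(m_c-m_0))\ne0.$$
Replace one summand $S_0\oplus S_c$ by a nonsplit extension. The result $E$ is semistable of class $v$, and $\dim\operatorname{Hom}(S_0,E)=\beta_0-1$. For a pure complex of type $\beta$, this dimension is $\beta_0$, since the cone in the proof of Lemma 6.1 now lies in degrees at least $1$. So $E$ is not a pure complex of type $\beta$. ∎

**Example 6.4.** Irreducibility can fail for $c=2$. Take $d\ge4$, degrees $(-2,-4,-6)$, type $(3,3,1)$ and $\theta=(-1,0,3)$. This is the class of the ideal sheaf of a complete intersection of three quadrics. Since $\beta_2=1$, every complex for which the maps $(*)$ are injective is stable.

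Truncated Koszul complexes therefore define a morphism $\operatorname{Gr}(3,H^0(\mathcal O(2)))\to K_\theta$ with closed image. This image contains the nonempty open set of stable complexes whose map out of $\mathcal O(-6)$ is given by a regular sequence. So it is an irreducible component.

Now take the truncated Koszul complex of $x_0,x_1,x_2$, and multiply its two differentials by $x_3$ and $x_4$ respectively. The result is stable. It lies outside this component, because the entries of its two differentials span different spaces of quadrics.
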